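\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\title[Minimal lc centres of threefolds]
{Minimal log canonical centres of threefolds are normal in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\wt}{\widetilde}
\newcommand{\rd}[1]{\lfloor #1\rfloor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{nothing}[thm]{}
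\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that the minimal log canonical centres of an excellent threefold pair are normal if the closed points have perfect residue fields of odd characteristic. Hence plt threefolds with non-normal centres exist over an algebraically closed field only in characteristic two. In characteristic two, we show that the failure of normality is unbounded. In characteristics three and five, normality fails on fourfolds and over imperfect residue fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Inductive arguments in the minimal model program proceed by restricting to log canonical centres. In characteristic zero the minimal ones are normal; in particular, so is the reduced boundary of a purely log terminal (plt) pair. Cascini and Tanaka \cite[Theorem 1.1]{CT} found a $\Q$-factorial plt threefold in characteristic two whose reduced boundary is not normal. This raises the problem of finding all the characteristics in which such a threefold exists.

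There is none in characteristic $p>5$, by Hacon and Xu \cite{HX}; see \cite{MSTWW,BMP,BK} for excellent schemes. In the same range, Arvidsson and Posva \cite{AP} proved that all minimal log canonical centres of threefolds are normal. For $p=3$ and $p=5$, the centre of a $\Q$-factorial plt threefold is normal up to a universal homeomorphism \cite{HWlow}. However, in these characteristics Kawamata--Viehweg vanishing fails on klt del Pezzo surfaces, and klt threefolds need not be Cohen--Macaulay \cite{Ber21,ABL}. Arvidsson and Posva ask whether plt centres and minimal centres are normal for $p=5$. For $p=3$, they construct a centre which is not even seminormal, although it is not minimal \cite[Theorem 3]{AP}.

Our main result settles both remaining characteristics.

\begin{thm}\label{intro-main}
Let $(X,\Delta)$ be a three dimensional log canonical pair, where $X$ is a normal excellent scheme with a dualising complex. Assume that the residue field of each closed point is perfect of odd characteristic. Then every minimal log canonical centre of $(X,\Delta)$ is normal. If $(X,\Delta)$ is plt, then $\rd{\Delta}$ is normal.
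\end{thm}

We do not assume that $X$ is $\Q$-factorial or that $\Delta$ has standard coefficients. It follows that \cite[Theorem 1.1]{CT} holds over an algebraically closed field of characteristic $p>0$ if and only if $p=2$. The failure of extension of pluri-canonical sections from a prime divisor, exhibited in \cite[Theorem 1.2]{CT}, is also confined to characteristic two:

\begin{thm}\label{intro-extension}
Let $Y\to Z$ be a projective birational morphism onto an affine threefold over an algebraically closed field of characteristic $p>2$. Let $(Y,E+B)$ be a plt pair such that $E=\rd{E+B}$ is prime and $K_Y+E+B$ is semi-ample. Then
\[
H^0(Y,\MO_Y(m(K_Y+E+B)))\to H^0(E,\MO_Y(m(K_Y+E+B))|_E)
\]
is surjective for all sufficiently divisible $m>0$.
\end{thm}

In characteristic two, a plt centre can be arbitrarily far from normal:

\begin{thm}\label{intro-two}
For every algebraically closed field $k$ of characteristic two and every integer $r>0$, there is an affine $\Q$-factorial three dimensional plt pair $(X,S)$ over $k$ such that the normalisation $S^\nu$ of the prime divisor $S$ is $\mathbb A^2_k$ and $\dim_k\MO_{S^\nu}/\MO_S\geq r$.
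\end{thm}

Finally, the assumptions on the dimension and on the residue fields in Theorem~\ref{intro-main} are both needed:

\begin{thm}\label{intro-four}
Over every algebraically closed field of characteristic three or five, there is a $\Q$-factorial four dimensional plt pair $(X,S)$ such that $S$ is a prime divisor which is not normal at the generic point of a curve. Localising at this point gives a three dimensional plt pair with imperfect residue field and non-normal centre.
\end{thm}

Non-normal plt centres of dimension growing linearly with $p$ were constructed by Bernasconi \cite{Ber19}. Our examples are quotients by vector fields. This follows Posva \cite{Pos}, who used such quotients to obtain locally stable families with non-$S_2$ fibres, including families of threefolds for $p=3$.

\subsection{Sketch of the proof}
Let $S$ be a component of $\rd{\Delta}$ and let $\Gamma$ be the different on $S^\nu$. The functions in the test ideal of $(S^\nu,\Gamma)$ lift to $X$. As in \cite{HX,Das}, this gives normality when the test ideal is trivial. Our starting point is that it suffices for the test ideal to contain the \emph{maximal} ideal, because constants always lift.

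For standard coefficients, the test ideal can only be non-trivial if some exceptional curve over $S^\nu$ has different at least $(\frac12,\frac23,1-\frac1p)$. We call such a point \emph{special}. Since the different has degree less than two, this inequality leaves very little room. We deduce that the test ideal of a special point contains the maximal ideal, for arbitrary coefficients (Proposition~\ref{p-special}). The fact that lowering coefficients on $\PP^1$ can restore $F$-regularity was used by Hacon and Witaszek to lift complements \cite{HW5}.

This proves normality when $S$ is $\Q$-Cartier. In general we take a plt blow-up with exceptional divisor $E$. Either the point is special on $S^\nu$, or $E$ is globally $+$-regular and functions can be lifted through $E$.

For a one dimensional centre we follow the strategy of \cite{Arv,AP}, and prove that $R^1g_*\MO_Y(-\Ex(g))=0$ on a dlt modification $g\colon Y\to X$. The usual restriction sequences may fail to be exact at special points. We show that the curve over such a point computes the log canonical threshold of a fibre. This allows us to absorb the defect into a vanishing theorem for surfaces.

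\section{Preliminaries}

\subsection{Notation}
We use the terminology of \cite{Kol13}. Boundaries are effective $\Q$-divisors, and $a(F;X,\Delta)$ denotes the log discrepancy. The components of $\rd{\Delta}$ count as log canonical (lc) centres. A coefficient is \emph{standard} if it equals $1-\frac1m$ for an integer $m\geq1$. For a $\Q$-divisor $A$ on $V$, we write $\MO_V(A)=\MO_V(\rd A)$ and $H^i(V,A)=H^i(V,\MO_V(A))$. Sections are regarded as rational functions. A tilde over a divisor denotes its proper transform.

Until Subsection~\ref{ss-proofs}, $(R,\mathfrak m)$ is a complete Noetherian local domain whose residue field $k$ is algebraically closed of characteristic $p\geq3$. Unless otherwise stated, curves, surfaces and threefolds are integral schemes of the corresponding absolute dimension which are projective over such a ring. Positivity of divisors is relative to $\Spec R$.

We will use the following consequence of Chevalley's lemma and Nakayama's lemma.

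\begin{lem}\label{l-chevalley}
Let $M$ be a finite $R$-module and let $M_0\supset M_1\supset\cdots$ be submodules with zero intersection. If $N\subset M$ is a submodule with $N+M_n=M$ for all $n$, then $N=M$.
\end{lem}

\subsection{Adjunction and the minimal model program}

\begin{nothing}[Adjunction]\label{n-adj}
We refer to \cite[Sections 3.3 and 4.1]{Kol13}. Let $(V,S+B)$ be lc, with $S$ prime. Then $(S^\nu,\Diff(B))$ is lc, and its lc centres map onto lc centres of $(V,S+B)$. In particular, it is dlt (resp.\ klt) if $(V,S+B)$ is dlt (resp.\ plt).

Assume that $(V,S+B)$ is dlt, and let $P\in S$ be a point of codimension one. Then $S$ is regular at $P$. There is an integer $m_P\geq 1$ such that $m_PD$ is Cartier at $P$ for every $\Z$-divisor $D$ on $V$, and
\[
\Diff(B)=\Bigl(1-\frac1{m_P}\Bigr)P+B|_S\quad\text{at }P.
\]
We set $\Diff(0):=\sum(1-\frac1{m_P})P$, even if $K_V+S$ is not $\Q$-Cartier. The point $P$ belongs to $\rd{\Diff(B)}$ if and only if it lies on $\rd B$, and then $(V,S+B)$ is simple normal crossing at $P$. Thus $\Diff(0)\leq\{\Diff(B)\}$. If $(V,S+B)$ is plt and $B$ has standard coefficients, then so does $\Diff(B)$.

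We say that a $\Q$-divisor $A$ is \emph{adapted} to a boundary $\Gamma$ if, whenever a coefficient of $A$ has denominator $b$ in lowest terms, the corresponding coefficient of $\Gamma$ is at least $1-\frac1b$. This implies $\{A\}\leq\Gamma$. By the above, if $D$ is a $\Q$-Cartier $\Z$-divisor whose support does not contain $S$, then $D|_{S^\nu}$ is adapted to $\Diff(0)$.
\end{nothing}

\begin{nothing}[Surfaces]\label{n-surf}
Dlt surfaces are $\Q$-factorial, and the minimal model program holds for excellent surfaces \cite{Tan}. We also use the following results \cite[Theorem 3.3 and Section 5]{Tan}. Let $\rho\colon T\to U$ be a projective morphism from a normal excellent surface with $\rho_*\MO_T=\MO_U$. Let $\Psi\geq0$ be such that $K_T+\Psi$ is $\Q$-Cartier.
\begin{enumerate}
\item If $\dim U\geq1$, $(T,\Psi)$ is klt, and $D$ is a $\Z$-divisor with $D-(K_T+\Psi)$ nef and big over $U$, then $R^1\rho_*\MO_T(D)=0$. When this difference is ample, it suffices that $T$ is klt and $(T,\Psi)$ is lc, since we may decrease $\Psi$ slightly.
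\item If $G$ is a curve of coefficient one in $\Psi$ and all coefficients of $\Diff_{G^\nu}(\Psi-G)$ are less than one, then $(T,\Psi)$ is plt near $G$.
\item If $-(K_T+\Psi)$ is nef and big over $U$, then the non-klt locus of $(T,\Psi)$ has connected or empty intersection with each fibre.
\end{enumerate}
\end{nothing}

The next result does not require any restriction on the characteristic.

\begin{thm}[Koll\'ar]\label{t-kollar}
Let $(X=\Spec R,\Delta)$ be a three dimensional lc pair. In each of the following cases, there is a projective birational morphism $g\colon Y\to X$ with the stated properties, where $\Delta_Y:=\wt\Delta+\Ex(g)$.
\begin{enumerate}
\item In general: $(Y,\Delta_Y)$ is dlt, $K_Y+\Delta_Y=g^*(K_X+\Delta)$, and all exceptional prime divisors are $\Q$-Cartier. There is an effective Cartier divisor $H$ with $\Supp H=\Ex(g)$ and $-H$ ample. Every lc centre of codimension at least two is the image of an exceptional divisor.
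\item If $(X,\Delta)$ is plt: $(Y,\Delta_Y)$ is dlt, $E=\Ex(g)$ is a $\Q$-Cartier prime divisor, and both $-E$ and $-(K_Y+\Delta_Y)$ are ample.
\end{enumerate}
\end{thm}

\begin{proof}
By \cite[Claim 8.2]{Kol21}, there is a non-trivial log resolution with an ample exceptional divisor, on which each lc centre is dominated by an lc place. Run the program of \cite[Theorems 2 and 9]{Kol21}. It contracts no lc place, and its output satisfies (1). In the plt case it ends with $X$, and its last step is a divisorial contraction as in (2).
\end{proof}

\subsection{Lifting sections}
Let $V$ be a normal integral scheme which is projective over $R$. For any $\Q$-divisor $\Delta$ on $V$, not necessarily effective, set
\[
\BB(V,\Delta):=\bigcap_{\pi\colon V'\to V}
\bigl\{\sigma(1)\mid\sigma\in\operatorname{Hom}_{\MO_V}(\pi_*\MO_{V'}(\pi^*\Delta),\MO_V)\bigr\}.
\]
Here $\pi$ runs over finite surjections from normal integral schemes, and $\sigma$ is extended to a linear map of function fields. If $M$ is Cartier and $\Delta+M\geq0$, then duality identifies $\BB(V,\Delta)$ with the space $\BB^0(V,\Delta+M;\MO_V(M))$ of \cite{BMP}. The definition gives:
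\begin{enumerate}
\item[(B1)] $\BB(V,\Delta)$ is an $H^0(V,\MO_V)$-submodule of $H^0(V,-\rd\Delta)$, and it grows when $\Delta$ decreases.
\item[(B2)] $\BB(V,\Delta+\dv\varphi)=\varphi\,\BB(V,\Delta)$.
\item[(B3)] $\BB(V,\Delta)\subset\BB(W,h_*\Delta)$ for a projective birational morphism $h\colon V\to W$ with $W$ normal.
\end{enumerate}
For $\Delta\geq0$, the pair $(V,\Delta)$ is \emph{globally $+$-regular} if $1\in\BB(V,\Delta)$. In this case (B1) and (B2) imply:
\begin{enumerate}
\item[(B4)] $H^0(V,A)\subset\BB(V,\Delta-A)$ for every $\Q$-divisor $A$.
\end{enumerate}
A pair is \emph{$+$-regular at} a closed point if its completion at that point is globally $+$-regular. Globally $F$-regular pairs are globally $+$-regular, and globally $+$-regular pairs are $+$-regular at all closed points \cite[Section 6]{BMP}. Regular schemes with zero boundary are $+$-regular at all closed points, by the direct summand theorem.

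\begin{thm}[{\cite[Theorem 7.2]{BMP}}]\label{t-lift}
Let $S$ be a prime divisor on $V$ and let $B$ be a $\Q$-divisor whose support does not contain $S$. Assume that $-(K_V+S+B)$ is $\Q$-Cartier, big and semi-ample. Then every element of $\BB(S^\nu,\Diff(B))$ is the restriction of an element of $\BB(V,B)$.
\end{thm}

To obtain this form, choose a Cartier divisor $M$ not containing $S$ with $B+M\geq0$. The cited theorem lifts sections to $\BB^0_S(V,S+B+M;\MO_V(M))$, which is contained in $\BB(V,B)$. If $V=\Spec R$, then bigness and semi-ampleness are automatic.

\section{Some lifting and vanishing criteria}

This section contains the results on surfaces which are used in Section~\ref{s-normal}. The key one is Proposition~\ref{p-special}.

\subsection{The projective line}

\begin{dfn}
A $\Q$-divisor $\Theta$ on $\PP^1_k$ is \emph{special} if there are distinct points $P_1,P_2,P_3$ such that
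\[
\Theta\geq\tfrac12P_1+\tfrac23P_2+\bigl(1-\tfrac1p\bigr)P_3.
\]
\end{dfn}

Away from any one point, a special divisor has degree at least $\frac76$. Hence, if its degree is at most two, then its coefficients are at most $\frac56$. We write $\Theta_P$ for the coefficient at $P$.

\begin{lem}\label{l-line}
Let $\Theta$ be an effective $\Q$-divisor on $\PP^1_k$ with $\deg\Theta<2$.
\begin{enumerate}
\item If $\Theta$ has standard coefficients and is not special, then $(\PP^1,\Theta)$ is globally $+$-regular.
\item If $\Theta$ is special and $\Theta_P\geq1-\frac1n$ for a point $P$ and an integer $n\geq1$, then $1\in\BB(\PP^1,\Theta-\frac1nP)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), either $\Theta$ is supported on at most two points, or its denominators are $(2,2,m)$, or they are $(2,3,m)$ with $3\leq m\leq5$ and $m<p$. Since $p\neq2$, these pairs are globally $F$-regular by \cite[Theorem 4.2]{Wat}.

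For (2), recall Fedder's criterion. A pair $(\PP^1,\Theta')$ is globally $F$-regular if, for each effective divisor $D$, there is a power $q$ of $p$ such that the form defining $\lceil q\Theta'\rceil+D$ is not in $(x^q,y^q)$. Note also that $p\in\{3,5\}$, and that the excess of $\Theta$ over $\frac12P_1+\frac23P_2+(1-\frac1p)P_3$ has degree less than $\frac1p-\frac16$.

Assume first that $n\in\{2,3\}$. Pick $P'\in\{P_2,P_3\}\setminus\{P\}$, and coordinates with $P'=\{y=0\}$. The effective divisor $\Theta'=\Theta-\frac1nP$ has coefficient less than one at $P'$. Away from $P'$ it has degree less than $2-\frac1n-\frac23\leq1$. For large $q$, the form in the criterion is therefore $y^aH$ with $a<q$, $\deg H<q$ and $y\nmid H$. It contains the monomial $x^{\deg H}y^a$, so the criterion applies.

Assume next that $n\geq4$. The bound on the excess shows that $n\leq5$ and $P=P_3$, after possibly exchanging $P_2$ and $P_3$ when $p=3$. If $\Theta_P\geq\frac45$, then
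\[
\Theta-\tfrac1nP\leq\tfrac12P_1+\tfrac23P_2+\tfrac35P_3+\Xi,
\qquad\Xi\geq0,\quad\deg\Xi<\tfrac1{30}.
\]
Otherwise $p=3$, $n=4$ and
\[
\Theta-\tfrac1nP=\tfrac12P_1+\tfrac23P_2+\tfrac12P_3+\Xi,
\qquad\Xi\geq0,\quad\deg\Xi<\tfrac1{12}.
\]
Use the first two rows of the following table in the former case, and the last row in the latter.
\[
\begin{array}{c|c|c|c|c}
p&q&\text{orders at }P_1,P_2,P_3&F&\text{a term of }F\\ \hline
3&27&14,\ 18,\ 17&x^{14}(x+y)^{18}y^{17}&2x^{23}y^{26}\\
5&25&13,\ 17,\ 15&x^{13}y^{17}(x+y)^{15}&3x^{23}y^{22}\\
3&9&5,\ 6,\ 5&x^{5}(x+y)^{6}y^{5}&2x^{8}y^{8}
\end{array}
\]
In suitable coordinates we get $\Theta-\frac1nP\leq\frac1q\dv F+\Xi$, with $\deg\Xi<\frac1q$ and $F\notin(x^q,y^q)$. For any power $q'$ of $p$, flatness of Frobenius gives
\[
\bigl((x^{qq'},y^{qq'}):F^{q'}\bigr)=\bigl((x^q,y^q):F\bigr)^{[q']}\subset(x^{q'},y^{q'}).
\]
Thus $F^{q'}H\notin(x^{qq'},y^{qq'})$ for every non-zero form $H$ of degree less than $q'$. Given $D$, the divisor $\lceil qq'\Xi\rceil+D$ has degree less than $q'$ for large $q'$. Hence $(\PP^1,\frac1q\dv F+\Xi)$ is globally $F$-regular, and we conclude by (B1).

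Finally, let $n=1$. For $i=2,3$, the case $n=2$ gives $1\in\BB(\PP^1,\Theta-P_i)$. By (B2), the space $\BB(\PP^1,\Theta-P)$ contains a function with divisor $P_i-P$. These two functions span $H^0(\PP^1,P)$, which contains $1$.
\end{proof}

\subsection{Special points}

\begin{dfn}
A two dimensional lc pair $(T,\Gamma)$ is \emph{special} at a closed point $t$ if there is a projective birational morphism $h\colon\wt T\to T$ from a normal surface such that $G:=\Ex(h)=h^{-1}(t)_{\rm red}\simeq\PP^1_k$, the pair $(\wt T,G)$ is plt near $G$, and $\Diff_G(\wt\Gamma)$ is special. We call $G$ a \emph{special curve}.
\end{dfn}

A special curve remains special if we increase $\Gamma$, keeping the pair lc. Since
\begin{equation}\label{e-degree}
\deg\Diff_G(\wt\Gamma)=2+a(G;T,\Gamma)\,G^2\leq2,
\end{equation}
it follows from \ref{n-surf}(2) that $(\wt T,G+\wt\Gamma)$ is plt near $G$. In particular, a special point does not lie on $\rd\Gamma$.

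\begin{lem}\label{l-dichotomy}
A two dimensional klt pair $(T,\Gamma)$ with standard coefficients is $+$-regular or special at each closed point $t$.
\end{lem}

\begin{proof}
Locally at $t$, take a non-trivial log resolution, and run the minimal model program over $T$ with all exceptional curves added to the boundary. Its last step $h\colon\wt T\to T$ contracts a curve $G\simeq\PP^1$, with $(\wt T,G+\wt\Gamma)$ plt and $-(K_{\wt T}+G+\wt\Gamma)$ ample over $T$. The different on $G$ has standard coefficients and degree less than two.

If it is not special, complete at $t$. Lemma~\ref{l-line}(1), Theorem~\ref{t-lift} and (B3) give an element of the ideal $\BB(T,\Gamma)$ which restricts to $1$ on $G$. This element is a unit.
\end{proof}

\begin{prop}\label{p-special}
Let $(T=\Spec R,\Gamma)$ be a two dimensional lc pair with a special curve $G$ such that $a(G;T,\Gamma)>0$. Let $A$ be a $\Q$-divisor adapted to $\Gamma$. Then
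\[
I:=H^0(\wt T,h^*A-\epsilon G)\subset\BB(T,\Gamma-A)\qquad\text{for }0<\epsilon\ll1.
\]
In particular, $\mathfrak m\subset\BB(T,\Gamma)$.
\end{prop}

\begin{proof}
Let $\Theta:=\Diff_G(\wt\Gamma)$. By \eqref{e-degree}, $\deg\Theta<2$. Take $0\neq\varphi\in I$. The divisor $A':=A+\dv\varphi$ is effective, non-zero and adapted to $\Gamma$. Thus there are a prime divisor $D$ and an integer $b\geq1$ such that
\[
A'\geq\tfrac1bD\quad\text{and}\quad\Gamma\geq\bigl(1-\tfrac1b\bigr)D.
\]
Pick $P\in\wt D\cap G$. Let $m=m_P$ be as in \ref{n-adj} for $(\wt T,G)$, and let $n:=mb$. Since $\wt D|_G\geq\frac1mP$, we have
\[
\tfrac1b\wt D|_G\geq\tfrac1nP\quad\text{and}\quad
\Theta_P\geq1-\tfrac1m+\bigl(1-\tfrac1b\bigr)\tfrac1m=1-\tfrac1n.
\]
Lemma~\ref{l-line}(2) gives $1\in\BB(G,\Theta-\frac1b\wt D|_G)$. The divisor $-(K_{\wt T}+G+\wt\Gamma-\frac1b\wt D)$ is ample. By Theorem~\ref{t-lift}, there is
\[
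u\in\BB(\wt T,\wt\Gamma-\tfrac1b\wt D)\subset\BB(T,\Gamma-A')
\quad\text{with}\quad u|_G=1.
\]
Then $\varphi u\in\BB(T,\Gamma-A)\subset H^0(T,A)$, where the inclusion holds because $\{A\}\leq\Gamma$. Moreover $\ord_G(\varphi-\varphi u)>\ord_G\varphi$, so that $\varphi u\in I$. We may now repeat the argument with $\varphi-\varphi u$. The result follows from Lemma~\ref{l-chevalley}, applied to the filtration of $I$ by $\ord_G$.
\end{proof}

\subsection{Log Fano surfaces}

\begin{prop}\label{p-fano}
Let $(E,C+\Gamma)$ be a two dimensional plt pair such that $C=\rd{C+\Gamma}$ is prime and $-(K_E+C+\Gamma)$ is ample. If $C$ lies in the closed fibre, so that $C\simeq\PP^1_k$, assume that $\Diff_C(\Gamma)$ is not special. Let $\Gamma_0\leq\Gamma$ have standard coefficients. Let $A$ be a $\Q$-divisor which is ample or zero, with $C\not\subset\Supp A$ and $\{A\}\leq\Gamma_0$. Then:
\begin{enumerate}
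\item $(E,\Gamma_0)$ is globally $+$-regular.
\item $H^0(E,A)\to H^0(C,A|_C)$ is surjective.
\item If $A$ is ample, then $H^1(E,A)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
The divisor $M:=-(K_E+C+\Gamma_0)$ is the sum of an ample divisor and $\Gamma-\Gamma_0$. If it is not ample, Nakai's criterion gives a curve $\ell$ in the closed fibre with $M\cdot\ell\leq0$. Then $\ell\subset\Supp\Gamma$ and $\ell^2<0$. Since $(K_E+C+\Gamma)\cdot\ell<0$, we can contract $\ell$. The image pair is again plt with ample anti-log-canonical divisor, and the different on $C$ does not increase.

After finitely many steps we obtain $\rho\colon E\to E'$ such that $\rho_*M$ is ample and $M=\rho^*\rho_*M+F$, with $F$ effective and exceptional. The divisor
\[
\Theta_1:=\Diff_C(\Gamma_0+F)=\Diff_{\rho(C)}(\rho_*\Gamma_0)\leq\Diff_C(\Gamma)
\]
has standard coefficients. We claim that $(C,\Theta_1)$ is globally $+$-regular. If $C\simeq\PP^1$, this is Lemma~\ref{l-line}(1). Otherwise $C$ is the spectrum of a discrete valuation ring. As $\rd{\Theta_1}=0$, the element $1$ is then part of a basis of $\pi_*\MO_{C'}(\pi^*\Theta_1)$ for every finite cover $\pi\colon C'\to C$.

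The divisor $A-(K_E+C+\Gamma_0+F)=A+\rho^*\rho_*M$ is big and semi-ample. By (B4) and Theorem~\ref{t-lift}, every element of $H^0(C,A|_C)$ lifts to
\[
\BB(E,\Gamma_0+F-A)\subset\BB(E,\Gamma_0-A)\subset H^0(E,A).
\]
This proves (2). For $A=0$, a lift of $1$ is a unit of the local ring $H^0(E,\MO_E)$. This proves (1).

If $E$ is not contained in the closed fibre, then (3) follows from \ref{n-surf}(1) with $\Psi=C+\Gamma-\{A\}$. Otherwise $E$ is a variety over $k$. By (1), the Frobenius map $\MO_E\to\mathrm{Fr}^e_*\MO_E(p^e\{A\})$ splits. Twisting by $\rd A$ and taking reflexive hulls, we see that $\MO_E(A)$ is a direct summand of $\mathrm{Fr}^e_*\MO_E(p^eA)$. Serre vanishing now gives (3).
\end{proof}

\subsection{Log Calabi--Yau fibrations}

\begin{prop}\label{p-cy}
Let $(T,\Gamma)$ be a two dimensional dlt pair whose image in $\Spec R$ has dimension one, and assume that $K_T+\Gamma\sim_\Q0$.
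\begin{enumerate}
\item $(T,\Gamma)$ has at most one special point.
\item Let $h\colon\wt T\to T$ extract a special curve $G$, or let $h$ be the identity and $G=0$. Let $A=L-\Phi$ be a $\Q$-divisor such that $L$ is ample, $0\leq\Phi\leq\rd\Gamma$ and $\{A\}\leq\{\Gamma\}$. Then $H^1(\wt T,h^*A-\epsilon G)=0$ for $0<\epsilon\ll1$.
\end{enumerate}
\end{prop}

\begin{proof}
The ring $H^0(T,\MO_T)$ is a complete discrete valuation ring. Let $F$ be the closed fibre over it, and let $c\geq0$ be maximal such that $(T,\Gamma^c:=\Gamma+cF)$ is lc. Then $(T,\Gamma^c)$ has an lc place with centre in $F$. We claim that, if $G$ is a special curve, then $G$ is the only such place. This implies (1).

Suppose that $G'\neq G$ is such a place. Since $(\wt T,G+\wt\Gamma^c)$ is plt near $G$, the centre of $G'$ on $\wt T$ is disjoint from $G$. Let $T'\to\wt T$ extract only $G'$; it is the identity if $G'$ is already a curve on $\wt T$. Let $K_{T'}+\Gamma'\sim_\Q0$ be the pull-back of $K_T+\Gamma^c$, and set $a:=a(G;T,\Gamma^c)\geq0$.

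As the base is henselian, there is a contraction $\rho\colon T'\to T''$ of all components of the closed fibre other than $G$ and $G'$ \cite[Section 6.7]{BLR}. Let $G^*$ be the $\rho$-numerically trivial $\Q$-divisor obtained by adding an effective $\rho$-exceptional divisor to $G$. It is supported on the fibre, so $G^*\cdot G=(G^*)^2\leq0$. The divisor $\Psi:=\Gamma'+aG^*$ is effective and contains $G$ and $G'$ with coefficient one. The different $\Diff_G(\Psi-G)$ is special, and its degree is $2+aG^*\cdot G\leq2$. By \ref{n-surf}(2), $G$ is a connected component of the non-klt locus of $(T',\Psi)$.

On the other hand, $\rho(G)$ meets $\rho(G')$, because the closed fibre of $T''$ is connected. Since $K_{T'}+\Psi$ is $\rho$-numerically trivial, this contradicts \ref{n-surf}(3). The claim follows.

We turn to (2). In both cases $(\wt T,G+\wt\Gamma^c)$ is lc, and $K_{\wt T}+G+\wt\Gamma^c\sim_\Q0$ by the claim. Write
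\[
\rd{h^*A-\epsilon G}=h^*A-\wt{\{A\}}-\beta G,\qquad0<\beta\leq1.
\]
We have $h^*\Phi=\wt\Phi$, since special points do not lie on $\rd\Gamma$. For $0<\delta\ll1$, set
\[
\Lambda:=(1-\beta+\delta)G+\wt\Gamma^c-\wt\Phi-\wt{\{A\}}.
\]
Then $0\leq\Lambda\leq G+\wt\Gamma^c$, and
\[
\rd{h^*A-\epsilon G}-(K_{\wt T}+\Lambda)\sim_\Q h^*L-\delta G
\]
is ample. As $\wt T$ is klt, \ref{n-surf}(1) applies.
\end{proof}

\section{Normality of minimal centres}\label{s-normal}

We first treat $\Q$-Cartier centres. We then apply the result to the exceptional divisors of the two models in Theorem~\ref{t-kollar}.

\subsection{$\Q$-Cartier centres}

\begin{prop}\label{p-cartier}
Let $(Y,\Delta)$ be a three dimensional dlt pair and let $E$ be a $\Q$-Cartier prime component of $\rd\Delta$. Then $E$ is normal.

Moreover, let $\Gamma_0:=\Diff_E(0)$, let $D$ be a $\Q$-Cartier $\Z$-divisor with $E\not\subset\Supp D$, and consider
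\[
\mathcal F_D:=\MO_Y(D)/\MO_Y(D-E)\subset\MO_E(D|_E).
\]
At each closed point $y\in E$, the following hold:
\begin{enumerate}
\item If $(E,\Gamma_0)$ is $+$-regular at $y$, then $\MO_Y(D)$ is Cohen--Macaulay and $\mathcal F_D=\MO_E(D|_E)$ at $y$.
\item Otherwise, $(E,\Gamma_0)$ has a special curve $G$ over $y$, and $\mathcal F_D$ contains $h_*\MO_{\wt E}(h^*(D|_E)-\epsilon G)$ at $y$ for $0<\epsilon\ll1$.
\end{enumerate}
\end{prop}

\begin{proof}
Normality, the Cohen--Macaulay property and the inclusions can be checked after replacing $Y$ by $\Spec\widehat\MO_{Y,y}$. Then $E$ is set-theoretically defined by one function $s$. By Grothendieck's connectedness theorem \cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA2}, $E\setminus\{y\}$ is connected. It is also regular, so $E$ is still irreducible. Thus $T:=E^\nu$ is local with residue field $k$. Let $\Gamma:=\Diff_T(\Delta-E)$. The pair $(T,\Gamma)$ is dlt and $(T,\Gamma_0)$ is klt.

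Assume that $(T,\Gamma_0)$ is $+$-regular. Choose $K_Y$ so that $E\not\subset\Supp(K_Y+E)$, and define $K_T$ by taking the residue. The formula in \ref{n-adj} shows that sections of $\MO_Y(K_Y+E-D)$ restrict to sections of $\rd{K_T+\Gamma_0-D|_T}=K_T-\rd{D|_T}$. Since $\{D|_T\}\leq\Gamma_0$, (B4) gives
\[
H^0(T,K_T-\rd{D|_T})\subset\BB(T,D|_T-K_T).
\]
Apply Theorem~\ref{t-lift} with $B=D-K_Y-E$, whose different is $D|_T-K_T$. We obtain an exact sequence
\begin{equation}\label{e-residue}
0\to\MO_Y(K_Y-D)\to\MO_Y(K_Y+E-D)\to\MO_T(K_T-\rd{D|_T})\to0.
\end{equation}
The last term has depth two, so the first map is injective on $H^2_y$. The same applies to a divisor linearly equivalent to $D-jE$, for every $j$. Hence $H^2_y(\MO_Y(K_Y-D))$ injects into
\[
\varinjlim_j H^2_y(\MO_Y(K_Y-D+jE))=H^2_y(\MO_Y(K_Y-D))[s^{-1}]=0.
\]
As $D$ is arbitrary, all three terms of \eqref{e-residue} are Cohen--Macaulay. Grothendieck duality now gives an exact sequence of Cohen--Macaulay modules
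\[
0\to\MO_Y(D-E)\to\MO_Y(D)\to\MO_T(D|_T)\to0.
\]
The second map is the restriction up to sign, as can be seen at the generic point of $E$. Taking $D=0$ shows that $E=T$, and (1) follows.

Assume now that $(T,\Gamma_0)$ is not $+$-regular. Lemma~\ref{l-dichotomy}, applied before completing, gives a special curve $G$. The pair $(Y,\Delta)$ is not simple normal crossing at $y$, so $y$ is not an lc centre. Thus $a(G;T,\Gamma)>0$. By Proposition~\ref{p-special},
\[
H^0(\wt T,h^*(D|_T)-\epsilon G)\subset\BB(T,\Gamma-D|_T).
\]
By Theorem~\ref{t-lift}, the right hand side lifts to $\BB(Y,\Delta-E-D)\subset H^0(Y,D)$. For $D=0$, we find that $\MO_E$ contains the maximal ideal of $\MO_T$. The two rings have the same residue field, so $E=T$. Now (2) follows.
\end{proof}

\subsection{Plt centres}

\begin{thm}\label{t-plt}
Let $(X=\Spec R,\Delta)$ be a three dimensional plt pair with $\rd\Delta\neq0$. Then $\rd\Delta$ is a normal prime divisor.
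\end{thm}

\begin{proof}
Take $g\colon Y\to X$ and $E$ as in Theorem~\ref{t-kollar}(2). The closed fibre of $g$ is contained in $E$, and $E$ is normal by Proposition~\ref{p-cartier}. No closed point of $Y$ is an lc centre of $(Y,\Delta_Y)$. Indeed, at such a point two components of $\rd{\wt\Delta}$ would meet along a curve not contained in $E$, whereas $(X,\Delta)$ is plt.

Thus $(E,\Diff_E(\wt\Delta))$ is plt. Its reduced boundary $C=E\cap\rd{\wt\Delta}$ is regular, and it is connected by \ref{n-surf}(3). Hence $C$ is irreducible. Each component of $\rd{\wt\Delta}$ meets the $\Q$-Cartier divisor $E$, and so contains $C$. Since $(Y,\Delta_Y)$ is simple normal crossing at the generic point of $C$, it follows that $S:=\rd\Delta$ is prime. Write $\Diff_E(\wt\Delta)=C+\Gamma$.

Let $T:=S^\nu$ and $\Gamma_T:=\Diff_T(\Delta-S)$, so that $(T,\Gamma_T)$ is klt. Let $\wt T$ be the normalisation of $\wt S$, and let $G\subset\wt T$ be the curve over $C$. Adjunction from $(Y,\Delta_Y)$ gives a plt pair on $\wt T$ with reduced boundary $G$. In particular $G\simeq C$. Note that $E|_{\wt T}=G$.

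Suppose first that $C$ lies in the closed fibre and that $\Diff_C(\Gamma)$ is special. Then $G$ is the exceptional locus of $\wt T\to T$. We have $\Diff_G(\wt\Gamma_T)=\Diff_C(\Gamma)$, because the two iterated residues at the generic point of $C$ agree up to sign. Thus $(T,\Gamma_T)$ is special. By Proposition~\ref{p-special} and Theorem~\ref{t-lift}, the maximal ideal of $\MO_T$ lifts to $R$. Hence $S=T$.

In all other cases, Proposition~\ref{p-fano} applies to $(E,C+\Gamma)$ with $\Gamma_0=\Diff_E(0)$. In particular, $(E,\Gamma_0)$ is $+$-regular at every closed point. Let $s$ be a local equation of $E$ at the generic point of $C$. Set $D:=\dv s-E$ and $A:=D|_E$. Then $D$ is ample and $C\not\subset\Supp D$. Proposition~\ref{p-cartier}(1) gives exact sequences
\[
0\to\MO_Y(nD-E)\to\MO_Y(nD)\to\MO_E(nA)\to0,
\]
where $nD-E\sim(n+1)D$. By Proposition~\ref{p-fano}(3), Serre vanishing and descending induction, $H^1(Y,nD)=0$ for $n\geq1$. Together with Proposition~\ref{p-fano}(2), this shows that
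\[
H^0(Y,nD)\to H^0(E,nA)\to H^0(C,nA|_C)
\]
is surjective for all $n\geq0$.

Take $0\neq\varphi\in\MO_T$ and let $n:=\ord_G\varphi$. Then $\varphi/s^n$ is a section of $nD|_{\wt T}$. Its restriction to $G\simeq C$ lifts to some $\psi\in H^0(Y,nD)$. We have $s^n\psi\in H^0(Y,-nE)\subset R$ and $\ord_G(\varphi-(s^n\psi)|_T)>n$. By Lemma~\ref{l-chevalley}, $R\to\MO_T$ is surjective.
\end{proof}

\subsection{One dimensional centres}

\begin{thm}\label{t-curve}
Let $(X=\Spec R,\Delta)$ be a three dimensional lc pair whose closed point $x$ is not an lc centre. Let $Z$ be a one dimensional lc centre. Then $Z$ is normal and is contained in every lc centre.
\end{thm}

\begin{proof}
Take $g\colon Y\to X$ and $H=\sum h_iE_i$ as in Theorem~\ref{t-kollar}(1), and let $E:=\sum E_i$. No lc centre of $(Y,\Delta_Y)$ is mapped to $x$. Hence each $E_i$ is mapped onto a curve. Each $E_i$ is normal by Proposition~\ref{p-cartier}.

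We first prove that
\begin{equation}\label{e-vanishing}
H^1(Y,-E)=0.
\end{equation}
We use a filtration similar to the one in \cite[Section 3.2]{CT}. The divisor $-\lceil\lambda H\rceil$ equals $-E$ for $0<\lambda\ll1$, and it has no $H^1$ when $\lambda$ is a large integer. As $\lambda$ increases, it drops by $E_i$ just after $\lambda h_i$ reaches an integer. We subtract the components one at a time. It then suffices to show that $H^1(\MO_Y(D)/\MO_Y(D-E_i))=0$ for every $\Z$-divisor of the form
\[
D=-\lambda H-\sum_{j\neq i}\theta_jE_j,\qquad\lambda\in\Q_{>0},\quad0\leq\theta_j\leq1.
\]
Let $T:=E_i$, $\Gamma:=\Diff_T(\Delta_Y-E_i)$ and $\Gamma_0:=\Diff_T(0)$. Replace $D$ by a linearly equivalent divisor whose support does not contain $T$. Then $A:=D|_T=L-\Phi$, where $L$ is ample and
\[
0\leq\Phi=\sum_{j\neq i}\theta_jE_j|_T\leq\rd\Gamma,\qquad\{A\}\leq\Gamma_0\leq\{\Gamma\}.
\]
A special point of $(T,\Gamma_0)$ is special for $(T,\Gamma)$. By Propositions~\ref{p-cartier} and \ref{p-cy}(1), there are $h$ and $G$ as in Proposition~\ref{p-cy}(2) such that
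\[
\mathcal G:=h_*\MO_{\wt T}(h^*A-\epsilon G)\subset\mathcal F_D\subset\MO_T(A).
\]
Proposition~\ref{p-cy}(2) and the Leray spectral sequence give $H^1(T,\mathcal G)=0$. Since $\mathcal F_D/\mathcal G$ has finite length, $H^1(T,\mathcal F_D)=0$. This proves \eqref{e-vanishing}.

It follows that $R\to H^0(E,\MO_E)$ is surjective. In particular, $E$ is connected. For $i\neq j$, every component of $E_i\cap E_j$ is a curve and an lc centre, so it is not mapped to $x$. Thus $g(E_i)=g(E_j)$ whenever $E_i$ meets $E_j$. Hence all $E_i$ are mapped onto $Z$. Therefore $Z$ is the only one dimensional lc centre, and $H^0(E,\MO_E)=\MO_Z$. The proper transform of a component $S$ of $\rd\Delta$ meets $E\supset g^{-1}(x)$ along an lc centre, so $S\supset Z$.

We claim that $E$ is $S_2$. At a point lying on only one component, $E$ is normal. A closed point $y\in E_i\cap E_j$ lies on the reduced part of the different on $E_i$, so it is not special. By Proposition~\ref{p-cartier}, both $\MO_Y$ and $\MO_Y(-E)$ are Cohen--Macaulay at $y$. Hence so is $E$.

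Finally, let $u\in\MO_{Z^\nu}$. Its pull-back is regular on $E\setminus g^{-1}(x)$ and on each normal surface $E_i$. The double curves of $E$ meet $g^{-1}(x)$ in finitely many points, so $u$ is regular on $E$ outside a finite set of closed points. As $E$ is $S_2$, we get $u\in H^0(E,\MO_E)=\MO_Z$.
\end{proof}

\subsection{Global consequences}\label{ss-proofs}

\begin{proof}[Proof of Theorem~\ref{intro-main}]
Let $Z$ be a minimal lc centre of positive dimension and let $z\in Z$ be a closed point. If $\dim\MO_{X,z}=2$, then $(X,\Delta)$ is plt at $z$ and $\rd\Delta$ is regular there. Otherwise, let $R$ be the completion of the strict henselisation of $\MO_{X,z}$. Its residue field is algebraically closed, and $\Spec R\to X$ is a regular morphism. A log resolution therefore pulls back to a log resolution. Hence the induced pair on $\Spec R$ is lc, and its lc centres are the components of the inverse images of those of $(X,\Delta)$.

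The inverse image $Z_R$ of $Z$ is reduced, and its components are minimal lc centres. In particular, the closed point is not an lc centre. If $\dim Z_R=1$, then $Z_R$ is irreducible and normal by Theorem~\ref{t-curve}. If $\dim Z_R=2$, the same theorem shows that there is no one dimensional lc centre. Then the pair is plt, and Theorem~\ref{t-plt} shows that its reduced boundary is normal and equal to $Z_R$. Both assertions follow by faithfully flat descent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-extension}]
Let $f\colon Y\to X$ be the birational contraction over $Z$ defined by $K_Y+E+B$. Set $\Delta:=f_*(E+B)$. Then $K_X+\Delta$ is ample and pulls back to $K_Y+E+B$. The only lc centre of $(X,\Delta)$ is $W:=f(E)$, which is normal by Theorem~\ref{intro-main}.

We claim that $f_*\MO_E=\MO_W$. By normality, it suffices to check this at the generic point of $W$. It is clear if $\dim W$ is zero or two. If $\dim W=1$, then $R^1f_*\MO_Y(-E)$ vanishes at that point by \ref{n-surf}(1), since $-E-(K_Y+B)$ is $f$-numerically trivial. This proves the claim. The theorem follows from the projection formula and Serre vanishing for the ideal sheaf of $W$.
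\end{proof}

\section{Examples}

It remains to prove Theorems~\ref{intro-two} and \ref{intro-four}. Here $k$ is algebraically closed of any characteristic $p>0$.

\subsection{Quotients by vector fields}

\begin{nota}\label{n-quotient}
Let $V$ be a normal $\Q$-factorial affine variety. Let $\partial\neq0$ be a derivation of $k(V)$ with $\partial^p\in k(V)\partial$. For a prime divisor $F$ with uniformiser $s$, write $\partial=s^n\partial'$, where $\partial'$ is regular and non-vanishing at the generic point of $F$. The integers $n$ are the coefficients of the divisor $\dv\partial$. We call $F$ \emph{invariant} if $\partial's\in(s)$.

Let $\pi\colon V\to X:=\Spec(\MO_V\cap\ker\partial)$. It is purely inseparable of degree $p$, and $X$ is normal and $\Q$-factorial. By \cite{RS}, the ramification index along $F$ is $1$ if $F$ is invariant and $p$ otherwise, and
\begin{equation}\label{e-RS}
K_V=\pi^*K_X+(p-1)\dv\partial.
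\end{equation}
This formula holds compatibly on all normal birational models.

Fix a normal invariant prime divisor $S_V$, and let $S:=\pi(S_V)$. Then $\pi^*S=S_V$, and $S_V\to S$ has degree $p$. Thus $\MO_{S^\nu}$ is the ring of functions on $S_V$ killed by the derivation induced by $\partial'$.
\end{nota}

The next formula is the usual computation of discrepancies for such a quotient (cf.\ \cite{Pos}).

\begin{lem}\label{l-quotient}
Let $F$ be a prime divisor over $V$ with valuation $v$. Let $F_X$ be the corresponding divisor over $X$, and let $e$ be the ramification index. Then
\[
e\cdot a(F_X;X,S)=a(F;V,S_V)-(p-1)\delta(v),
\]
where $\delta(v):=\min_{\varphi\in k(V)^\times}v(\partial\varphi/\varphi)-v(\dv\partial)$.
\end{lem}

\begin{proof}
Write $\partial=s^n\partial'$ along $F$. Comparing \eqref{e-RS} on $V$ and on a model containing $F$, we get
\[
a(F;V,S_V)-1=e\,(a(F_X;X,S)-1)+(p-1)(n-v(\dv\partial)).
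\]
If $F$ is invariant, then $e=1$ and $\min v(\partial\varphi/\varphi)=n$. Otherwise $e=p$ and this minimum is $n-1$.
\end{proof}

\subsection{Threefolds in characteristic two}

\begin{proof}[Proof of Theorem~\ref{intro-two}]
Grade $A:=k[x,y,t,u^{\pm1}]$ by giving $x,y,t,u$ the degrees $4r-1$, $1$, $4r-3$, $-2$. The derivation
\[
D:=x^2\partial_x+y^{4r}\partial_y+t\,\partial_u
\]
is homogeneous of degree $4r-1$, and $D^2=0$. Let $V:=\Spec A_0$. Setting $u=1$ identifies $A_0$ with the second Veronese subring of $k[x,y,t]$. Thus $V$ is a $\Q$-factorial toric threefold with toric divisors $V_x,V_y,V_t$. The derivation $\partial:=x^{-1}D$ acts on $k(V)$ and satisfies $\partial^2=\partial$.

Consider the elements $\alpha=y^2u$, $\beta=xyu^{2r}$ and $\gamma=xtu^{4r-2}$ of $A_0$. We have
\[
\frac{\partial\alpha}{\alpha}=\frac{t}{xu},\qquad
\frac{\partial\beta}{\beta}=1+\frac{y^{4r-1}}{x},\qquad
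\frac{\partial\gamma}{\gamma}=1.
\]
Since $\partial\MO_V\subset\MO_V(V_x)$, these formulas show that $\dv\partial=-V_x$ and that $S_V:=V_t$ is invariant. Define $(X,S)$ as in Notation~\ref{n-quotient}.

Let $F$ be exceptional over $V$, with valuation $v$. The toric pair $(V,V_t)$ is plt and $(V,V_x+V_y+V_t)$ is lc. Hence $a(F;V,V_t)$ is positive and at least $v(V_x)+v(V_y)$. Taking $\varphi=\gamma,\ \beta/\gamma$ gives
\[
\delta(v)\leq\min\{v(V_x),\,(4r-1)v(V_y)\}.
\]
If $\delta(v)>0$, then $v(V_y)>0$, and so $a(F;V,V_t)>\delta(v)$. This inequality also holds if $\delta(v)\leq0$. By Lemma~\ref{l-quotient}, $(X,S)$ is plt.

Let $\alpha':=x^2u^{4r-1}$. Then $\MO_{V_t}=k[\alpha,\alpha',\beta]/(\beta^2-\alpha\alpha')$. The induced derivation kills $\alpha$ and $\alpha'$ but not $\beta$. Thus $\MO_{S^\nu}=k[\alpha,\alpha']$.

Suppose that $\varphi=\sum c_n\alpha^n$ lies in $\MO_S$, where $c_n\in k$ and $n$ runs over the $r$ odd integers between $0$ and $2r$. Then $D(\varphi+t\psi)=0$ for some $\psi\in A$. Dividing by $t$, we obtain
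\[
\sum c_ny^{2n}u^{n-1}=D\psi\in(x^2,y^{4r},t)A.
\]
Since $2n<4r$, all $c_n$ vanish. Therefore $\dim_k\MO_{S^\nu}/\MO_S\geq r$.
\end{proof}

\subsection{Fourfolds in characteristics three and five}

\begin{proof}[Proof of Theorem~\ref{intro-four}]
Let $(p,c)=(3,3)$ or $(5,2)$. On $V:=\Spec k[x,y,t,u]$, consider
\[
\partial:=y\,\partial_x+x^c\partial_y+t\,\partial_u.
\]
The successive derivatives of $x$ are $y,\ x^3,\ 0$ if $p=3$. They are $y,\ x^2,\ 2xy,\ 2y^2+2x^3,\ 0$ if $p=5$. It follows that $\partial^p=0$. Moreover $\dv\partial=0$, and $S_V:=\{t=0\}$ is invariant. Define $(X,S)$ as in Notation~\ref{n-quotient}.

Let $F$ be exceptional over $V$, with valuation $v$. Then
\[
\delta(v)\leq v(y)-v(x)\quad\text{and}\quad\delta(v)\leq c\,v(x)-v(y).
\]
Add these inequalities with weights $(2,1)$ if $p=3$, and with weights $(3,2)$ if $p=5$. This gives
\[
p\,\delta(v)\leq v(x)+v(y)\leq a(F;V,S_V).
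\]
As $a(F;V,S_V)>0$, Lemma~\ref{l-quotient} shows that $(X,S)$ is plt.

The function $u$ belongs to $\MO_{S^\nu}$. Let $\eta$ be the generic point of the curve $\{x=y=t=0\}$. If $S$ were normal at $\pi(\eta)$, then we would have
\[
0=\partial(u+t\psi)=t(1+\partial\psi)
\]
for some $\psi\in\MO_{V,\eta}$. This is impossible, because $\partial\psi\in(x,y,t)$.
\end{proof}

\end{document}
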